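# Local Max-Cut on arbitrary graphs in smoothed time $\phi\, n^{O(\log\log\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the edge weights of an arbitrary $n$-vertex graph be independent, supported on $[-1,1]$, with densities at most $\phi$. We prove that the longest execution of the FLIP algorithm for local Max-Cut has expected length $\phi\,n^{O(\log\log\log n)}$. The best previous bound was $\phi\,n^{O(\sqrt{\log n})}$. For graphs of arboricity $\alpha$ we obtain $\phi\,2^{O(\alpha)}n^{O(1)}$. For local Max-$k$-Cut with fixed $k$ we lower the exponent from $O(\log n)$ to $O(\log\log n)$. The main tool is an incompressibility lemma that replaces the usual union bound and allows the same linear constraint on the weights to be counted many times.

## 1. Introduction

Let $G=(V,E)$ have $n$ vertices and edge weights $w_e$. The FLIP algorithm starts from any cut and repeatedly moves one vertex to the other side, as long as this strictly increases the weight of the cut. Finding a local optimum is PLS-complete, and FLIP can take exponentially many steps [SY91].

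In the smoothed model, the $w_e\in[-1,1]$ are independent and have densities at most $\phi$. Non-edges are not perturbed. Let $\mathsf{Len}$ be the length of the longest improving sequence, over all initial cuts and all pivot choices. The central open question is whether $\mathsf{Len}$ is polynomial in $n$ and $\phi$ on every graph.

**Previous results.**

- For arbitrary graphs, Etscheid and Röglin [ER17] proved the bound $\phi n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [CGVYZ20] improved it to $\phi n^{O(\sqrt{\log n})}$, which to our knowledge is the best known.
- Polynomial bounds are known for complete graphs [ABPW17, BCC21] and for graphs of logarithmic maximum degree [ET11, GGM22].
- For arboricity $\alpha$, Schwartzman [Sch24] proved the bound $\phi n^{O(\alpha/\log n+\log\alpha)}$, and a polynomial bound when $\alpha=O(\log^{1-\delta}n)$.
- In local Max-$k$-Cut, a move transfers one vertex between two of $k$ parts. For fixed $k$ and arbitrary graphs, Bibak, Carlson and Chandrasekaran [BCC21] proved the bound $\phi n^{O(k^2\log n)}$.

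**New results.** Logarithms are base 2, and $n$ is sufficiently large throughout.

**Theorem 1.** For every graph, $\mathbb E[\mathsf{Len}]\le\phi\,n^{O(\log\log\log n)}$.

**Theorem 2.** For every graph of arboricity $\alpha$, $\mathbb E[\mathsf{Len}]\le\phi\,2^{O(\alpha)}n^{O(1)}$. In particular, FLIP has smoothed polynomial complexity when $\alpha=O(\log n)$.

**Theorem 3.** For local Max-$k$-Cut with fixed $k\ge2$, on every graph, $\mathbb E[\mathsf{Len}]\le\phi\,n^{O(k\log\log n)}$.

By Markov's inequality, the same bounds hold with probability $1-n^{-c}$ for any constant $c$. We do not prove a polynomial bound for all graphs, and that question remains open.

**Method.** As observed in [ER17], two low-gain flips of the same vertex give a linear form in the weights that is nearly zero. Earlier proofs for general graphs find a short part of the execution that contains many linearly independent forms, and then take a union bound. A repeated form contributes nothing to such an argument.

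Lemma 4 shows that repeated forms can be counted again, provided they are read from disjoint members of a laminar family. Theorems 2 and 3 follow quickly. For Theorem 1, we first compress the execution onto a tree of depth $O(\log n)$. We then apply the argument of Theorem 3 to heights in that tree instead of to times.

## 2. Preliminaries

### Slow sequences

Put $D=\lceil2\log n\rceil$ and $T=2^D$, so that $n^2\le T<2n^2$. Consider $T$ flips at times $0,\dots,T-1$. Flip $t$ moves the vertex $v_t$ and changes the configuration $\sigma_t\in\{0,1\}^V$ to $\sigma_{t+1}$. The sequence is *$\varepsilon$-slow* if every gain lies in $(0,\varepsilon]$.

Write $w_v=(w_{uv})_{u\in N(v)}$. The *view* of flip $t$ is $p_t=\sigma_t|_{N(v_t)}$. If $v_t=v$, the gain of flip $t$ is
$$(2\sigma_t(v)-1)\sum_{u\in N(v)}w_{uv}\,(2\sigma_t(u)-1).$$
Hence an $\varepsilon$-slow sequence has two properties.

- **(F1)** If $s,t$ are flips of $v$, then $|w_v\cdot(p_t-p_s)|\le\varepsilon$.
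- **(F2)** If $s,t$ are consecutive flips of $v$, then $p_s\ne p_t$. Otherwise their gains would have opposite signs.

A *relation of $v$* is a vector $z\in\mathbb Z^{N(v)}$ with $\|z\|_\infty\le n$ and $|w_v\cdot z|\le n\varepsilon$.

The *record* of flip $t$ is $x_t=(t,v_t,\sigma_t(v_t))$, which has $O(\log n)$ bits. For a time interval $I=[a,b)$, let $x_I$ be the list of its records. From $x_I$ one can compute $\sigma_t-\sigma_s$ for all $s,t\in[a,b]$.

A *node* is a dyadic interval $I=[j2^h,(j+1)2^h)\subseteq[0,T)$, and $h$ is its *height*. The nodes form a binary tree. The left and right halves of $I$ are $I^0$ and $I^1$. We say that $I$ *splits* $v$ if $v$ flips in both halves.

### Kolmogorov complexity

Let $K(x\mid y)$ be the length of a shortest program that outputs $x$ given $y$ and the graph $G$. Write $K(x)$ when $y$ is empty. We use two standard facts [LV19].

1. Fewer than $2^{m+1}$ strings have complexity at most $m$.
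2. (Kolmogorov–Levin.) For strings of length $n^{O(1)}$, we have $K(x,y)=K(x)+K(y\mid x)\pm O(\log n)$.

Both facts remain true when an arbitrary extra string is added to every condition, with constants independent of that string. Up to $O(\log n)$ terms, the second fact gives
$$K(x,y)\le K(x)+K(z\mid x)+K(y\mid z),\qquad K(y\mid z)\le K(y)+K(z\mid y)-K(z).$$
Combining these yields the standard bound on common information:
$$K(x,y)\le K(x)+K(y)-K(z)+K(z\mid x)+K(z\mid y)+O(\log n).\tag{1}$$

## 3. Certificates

A family of sets is *laminar* if any two members are disjoint or nested. Fix an absolute constant $c_0$, large enough for the decoding procedures used below.

**Definition.** Given $w$ and $\varepsilon$, a *certificate* consists of:

- strings $s_1,\dots,s_N$, whose number and total length are at most $n^{10}$;
- a laminar family of nonempty subsets of $\{1,\dots,N\}$;
- a set of *entries* $(v,P,Z)$, where $P$ is in the family and $Z$ is a nonempty, linearly independent set of relations of $v$.

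Writing $s_P=((i,s_i))_{i\in P}$, we require:

- **(C1)** $K(z\mid s_P)\le c_0\log n$ for every entry $(v,P,Z)$ and every $z\in Z$;
- **(C2)** distinct entries with the same vertex $v$ have disjoint sets $P$.

The *cost* of the certificate is $N\log n+\sum_iK(s_i)$. Its *value* is the sum of $|Z|$ over all entries.

Relations in different entries need not be independent. They may even be equal.

**Lemma 4.** There is an absolute constant $C_0$ such that the following holds for all $\varepsilon>0$ and $\beta\ge1$. With probability at least $1-n^{\beta+C_0}\max(\phi\varepsilon,2^{-n^2})$, every certificate satisfies
$$\text{value}\le\frac{C_0\cdot\text{cost}}{\beta\log n}.$$

*Proof.* Set
$$\eta=\max(\phi\varepsilon,2^{-n^2}),\qquad B=\lfloor\log(1/\eta)\rfloor\le n^2,\qquad \theta=B-(\beta+C_1)\log n,$$
where $C_1$ is a large constant and $C_0\ge C_1+3$. We may assume $\theta\ge\log n$, since otherwise the probability bound is vacuous.

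**Step 1: uniform bits.** Let $q_e=\lfloor w_e/\varepsilon\rfloor$. It takes finitely many values, each with probability at most $2^{-B}$. Any such distribution is a mixture of uniform distributions on sets of size $2^B$, because these are the vertices of the polytope of such distributions (cf. [CG88]).

We may therefore assume that $q_e$ is the $\xi_e$-th element of a random set $S_e$ of size $2^B$. Here the strings $\xi_e\in\{0,1\}^B$ are uniform, mutually independent, and independent of all the sets $S_e$.

**Step 2: the good event.** Give the vertices distinct nonzero labels in $\mathbb F_2^\ell$, where $2^\ell\le2n$. For each $a\in\mathbb F_2^\ell$, form the set $A$ of vertices whose label has inner product 1 with $a$. For uniform $a$ and $u\ne v$, we have $\Pr[v\in A,\ u\notin A]=1/4$.

Fix one of these sets $A$. For $v\in A$, let $\xi_v$ be the concatenation of the strings $\xi_{uv}$ with $u\in N(v)\setminus A$. Different vertices of $A$ use disjoint sets of edges. For $U\subseteq A$, put
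$$W_U=((v,\xi_v))_{v\in U},\qquad \|U\|=\sum_{v\in U}|\xi_v|.$$
Let $K_A$ denote complexity given, in addition, $A$, $B$, all sets $S_e$, and the strings $\xi_e$ of all edges that do not join $A$ to its complement.

The good event is that, for every such $A$ and every $U\subseteq A$,
$$K_A(W_U)\ge\|U\|-\theta|U|.\tag{2}$$
Given the side information, $W_U$ is uniform on $2^{\|U\|}$ strings. So the good event fails with probability at most
$$2n\sum_{\emptyset\ne U\subseteq V}2^{1-\theta|U|}\le8n^22^{-\theta}\le n^{\beta+C_0}\eta.$$
Assume from now on that (2) holds, and take any certificate.

**Step 3: choosing $A$.** For each entry $(v,P,Z)$, fix $|Z|$ coordinates on which $Z$ forms a nonsingular matrix. The rank of $Z$ restricted to $N(v)\setminus A$ is at least the number of these coordinates outside $A$.

Discard the entries with $v\notin A$. In each other entry, keep a maximal subset of $Z$ whose restrictions to $N(v)\setminus A$ are independent, and discard the entry if this subset is empty. By averaging, for some $A$ the total number $r$ of remaining relations is at least $\text{value}/4$. Fix this $A$.

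For a remaining entry $(v,P,Z)$, the string $\xi_v$ can be described, given $s_P$ and the side information, with
$$|\xi_v|-|Z|B+O(|Z|\log n)\tag{3}$$
bits, as follows. Give $v$ and a program for each $z\in Z$, using (C1). Give the integers $\sum_uz(u)q_{uv}$ for $z\in Z$, each of which has absolute value at most $n+n^2$. Name $|Z|$ coordinates outside $A$ on which $Z$ is nonsingular, and write out $\xi_{uv}$ for all other $u\in N(v)\setminus A$. Solving a linear system recovers the omitted $q_{uv}$, and hence the omitted $\xi_{uv}$.

**Step 4: merging.** Choose a binary tree with leaves $1,\dots,N$ in which every member of the laminar family is the leaf set of a subtree. Identify subtrees with their leaf sets. For a subtree $P$, let $U_P$ be the set of vertices that have a remaining entry whose set is contained in $P$. Let $r_P$ be the number of remaining relations in entries whose set equals $P$. Define
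$$g(P)=K_A(s_P,W_{U_P})-\|U_P\|.$$

Suppose $P$ has children $P_0,P_1$, and put $M_P=U_{P_0}\cap U_{P_1}$. The string $W_{M_P}$ can be computed from either of $W_{U_{P_0}}$ and $W_{U_{P_1}}$ together with the list $M_P$. Apply (1) with $z=W_{M_P}$, and then (2). With $U=U_{P_0}\cup U_{P_1}$, this gives
$$K_A(s_P,W_U)-\|U\|\le g(P_0)+g(P_1)+\theta|M_P|+O((1+|M_P|)\log n).$$
By (C2), a vertex with an entry at $P$ does not belong to $U$. Adding these vertices by (3), we obtain
$$g(P)\le g(P_0)+g(P_1)+\theta|M_P|-r_PB+O((1+|M_P|+r_P)\log n).$$
At a leaf $P=\{i\}$, we similarly have $g(P)\le K(s_i)-r_PB+O((1+r_P)\log n)$. At the root, (2) gives $g(\mathrm{root})\ge-\theta|U_{\mathrm{root}}|-O(1)$.

A vertex with $j\ge1$ remaining entries belongs to exactly $j-1$ of the sets $M_P$. Hence $|U_{\mathrm{root}}|+\sum_P|M_P|\le r$. Summing the inequalities over the tree yields
$$r\,\bigl(B-\theta-O(\log n)\bigr)\le\sum_iK(s_i)+O(N\log n).$$
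For $C_1$ large enough, the left side is at least $r\beta\log n$. Since $r\ge\text{value}/4$, the lemma follows. ∎

**Corollary 5.** Let $\gamma\ge1$. Suppose that, for all $w$ and $\varepsilon$, every $\varepsilon$-slow sequence of length $T$ yields a certificate of positive value with $\text{cost}\le\gamma\log n\cdot\text{value}$. Then $\mathbb E[\mathsf{Len}]\le\phi n^{O(\gamma)}$. The same holds for Max-$k$-Cut.

*Proof.* By Lemma 4 with $\beta=2C_0\gamma$, an $\varepsilon$-slow sequence exists with probability at most $n^{O(\gamma)}(\phi\varepsilon+2^{-n^2})$.

The total gain of an execution is at most $n^2$. So if $\mathsf{Len}\ge jT$, some block of $T$ consecutive moves is $(n^2/j)$-slow. No configuration repeats, so $\mathsf{Len}\le2^{n^2}$. Since $\phi\ge1/2$,
$$\mathbb E[\mathsf{Len}]\le T+T\sum_{j=1}^{2^{n^2}}n^{O(\gamma)}\Bigl(\frac{\phi n^2}{j}+2^{-n^2}\Bigr)\le\phi n^{O(\gamma)}.\qquad∎$$

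### Proof of Theorem 2

Fix a slow sequence. For a node $I$, let $a(I)$ be the number of vertices that flip in $I$, and let $b(I)$ be the number that $I$ splits. Then $a(I^0)+a(I^1)=a(I)+b(I)$.

Some node has $b(I)\ge0.4\,a(I)$. Otherwise, summing over the nodes of each height would give $T\le1.4^Dn<\sqrt T\,n\le T$.

For such a node $I$, form a single string. It lists the vertices that flip in $I$ and, for each split vertex, the difference of its views at two consecutive flips in $I$. These differences are nonzero relations by (F1) and (F2). They are supported on the listed vertices, which span at most $\alpha\,a(I)$ edges.

This is a certificate of cost $O(a(I)(\log n+\alpha))$ and value $b(I)$. Apply Corollary 5 with $\gamma=O(1+\alpha/\log n)$. ∎

## 4. Laminar families of intervals

Let $\mathcal F$ be a family of integer intervals and $X$ a nonempty finite set of integers. Define $\nu_{\mathcal F}(X)$ as the largest number of pairwise disjoint members of $\mathcal F$ that each lie in $[\min X,\max X]$ and contain at least two points of $X$.

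**Lemma 6.** Let $N\ge4$ and $\kappa=\lceil\log\log N\rceil$. There is a random laminar family $\mathcal F$ of intervals such that every nonempty $X\subseteq[0,N)$ satisfies
$$\mathbb E\,\nu_{\mathcal F}(X)\ge\frac{|X|-1}{4(\kappa+1)}-\frac12.$$

*Proof.* Increase $N$ to $2^{2^\kappa}$.

**The families.** For $s\in\{2,4,\dots,2^\kappa\}$, let $\mathcal F_s^+$ consist of the intervals $[a,b)\subseteq[0,N)$ such that, for some $j\ge0$,

- $2^{js}$ divides $a$, and
- $b$ is the least multiple of $2^{(j+1)s}$ greater than $a$.

This family is laminar. Members with the same $j$ are disjoint or share their right endpoint. A member with parameter $j$ is a union of dyadic intervals of length $2^{js}$, and a member with a smaller parameter lies inside a single dyadic interval of that length.

Let $\mathcal F_s^-$ be the mirror image of $\mathcal F_s^+$ under $x\mapsto N-1-x$. With probability $1/2$, let $\mathcal F$ be the family of dyadic intervals. Otherwise choose one of the $2\kappa$ families $\mathcal F_s^\pm$ uniformly.

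Write $X=\{a_0<\dots<a_q\}$. For $1\le i\le q$, let $c_i$ be the integer of largest 2-adic valuation in $(a_{i-1},a_i]$, and let $h_i\in[0,2^\kappa)$ be this valuation. Between two integers of equal valuation there is one of larger valuation. Hence $c_i$ is unique and $h_i\ne h_{i+1}$.

**Valleys.** Call $i$ a *valley* if $h_{i-1}>h_i<h_{i+1}$, and let $\rho$ be the number of valleys. At a valley, the dyadic interval $[c_i-2^{h_i},c_i+2^{h_i})$ contains $a_{i-1}$ and $a_i$, and lies in $[c_{i-1},c_{i+1})$. No two valleys are adjacent, so the dyadic family has $\nu(X)\ge\rho$.

**Monotone runs.** The sequence $h_1,\dots,h_q$ can be partitioned into at most $2\rho+2$ strictly monotone runs. Consider an increasing run with indices $i_0,\dots,i_1$.

For $i_0\le i<i_1$, let $J_i$ be the smallest dyadic interval containing $h_i$ and $h_{i+1}$. These intervals are distinct, because the right half of $J_i$ starts in $(h_i,h_{i+1}]$. At most $\kappa$ of them contain $h_{i_1}$. Discard those indices $i$.

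For each other $i$, write $J_i=[js,(j+1)s)$, and let $b_i$ be the least multiple of $2^{(j+1)s}$ greater than $c_i$. Then $[c_i,b_i)\in\mathcal F_s^+$. This interval contains $a_i$ and $a_{i+1}$, since $(a_{i-1},a_{i+1}]$ contains no multiple of $2^{(j+1)s}$.

Moreover, $b_i\le c_{i'}$ whenever $i'>i$ and $h_{i'}\ge(j+1)s$. This applies to $i'=i_1$, and to every later index $i'$ of the run with $|J_{i'}|=s$. So the intervals obtained for a given $s$ are disjoint and lie in $[c_{i_0},c_{i_1})$.

Decreasing runs are handled symmetrically by the families $\mathcal F_s^-$. The ranges $[c_{i_0},c_{i_1})$ of different runs are disjoint. Hence
$$\sum_{s,\pm}\nu_{\mathcal F_s^\pm}(X)\ge q-(2\rho+2)(\kappa+1).$$
Each $\mathcal F_s^\pm$ is chosen with probability at least $1/(4(\kappa+1))$. Therefore
$$\mathbb E\,\nu_{\mathcal F}(X)\ge\frac\rho2+\frac{q}{4(\kappa+1)}-\frac{\rho+1}{2}=\frac{q}{4(\kappa+1)}-\frac12.\qquad∎$$

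### Proof of Theorem 3

Fix an $\varepsilon$-slow sequence. The record of a move now includes the old and new parts of the vertex. For each vertex $v$ that moves, let $X_v$ be the set of times of its moves numbered $1,k+1,2k+1,\dots$. Then $\sum_v|X_v|\ge T/k$.

Suppose an interval $I$ contains two points of $X_v$. Then $I$ contains a stretch of at most $k$ consecutive moves of $v$ that returns $v$ to the part where the stretch began. As in [BCC21], we add the gains of these moves. The sum is $w_v\cdot z\in(0,k\varepsilon]$, where
$$z(u)=\sum_{t\text{ in the stretch}}\bigl(\mathbf 1[\sigma_t(u)=\sigma_t(v)]-\mathbf 1[\sigma_t(u)=\sigma_{t+1}(v)]\bigr).$$
If $u$ does not move in $I$, this sum telescopes to zero. Otherwise it can be computed from $x_I$ and the endpoints of the stretch. So $z$ is a nonzero relation of $v$ with $K(z\mid x_I)=O(\log n)$.

By Lemma 6, some laminar family $\mathcal F$ has $\sum_v\nu_{\mathcal F}(X_v)=\Omega(T/(k\log\log n))$. Taking the records as strings gives a certificate of this value and of cost $O(T\log n)$. Apply Corollary 5. ∎

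The case $k=2$ already gives $\phi n^{O(\log\log n)}$ for Max-Cut. The next section gains one more logarithm.

## 5. Proof of Theorem 1

Fix $w$ and an $\varepsilon$-slow sequence of length $T$. Let $R$ be the largest value of a certificate of cost at most $C_2T\log n$, where $C_2$ is a sufficiently large absolute constant. We will prove that
$$T=O(R\log\log D).\tag{4}$$
Corollary 5 with $\gamma=O(\log\log D)=O(\log\log\log n)$ then gives Theorem 1.

For a vertex $v$ and a node $I$, define:

- $m_v(I)$, the number of flips of $v$ in $I$;
- $\mathcal A_v(I)$, the real affine hull of the views of these flips;
- $L_v(I)$, the span of the differences of these views, and $r_v(I)=\dim L_v(I)$.

A *splitting pair* is a pair $(v,I)$ such that $I$ splits $v$. A vertex with $m\ge1$ flips is split by exactly $m-1$ nodes. So there are between $T-n$ and $T$ splitting pairs.

Suppose that for each $v$ we are given a family $\mathcal W_v$ of disjoint nodes. Then
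$$\sum_v\sum_{I\in\mathcal W_v}r_v(I)\le R.\tag{5}$$
To see this, take the records as strings and the nodes as the laminar family. For each $I\in\mathcal W_v$ with $r_v(I)>0$, make an entry from a basis of $L_v(I)$ consisting of differences of views.

### 5.1 Information known to both halves

**Lemma 7.** For each non-leaf node $I$, let $y_I$ be a string of length $n^{O(1)}$ with $K(y_I\mid x_{I^0})\le b_I$ and $K(y_I\mid x_{I^1})\le b_I$. Then
$$\sum_IK(y_I)\le2\sum_Ib_I+O(T\log n).$$

*Proof.* By (1),
$$K(y_I)\le K(x_{I^0})+K(x_{I^1})-K(x_I)+2b_I+O(\log n).$$
The sum over the $T-1$ non-leaf nodes telescopes, and each leaf has complexity $O(\log n)$. ∎

Call a splitting pair $(v,I)$ *fresh* if $m_v(I)\le8D$ and $\mathcal A_v(I^0)\cap\mathcal A_v(I^1)=\emptyset$.

**Lemma 8.** There are $O(R\log\log D)$ fresh pairs.

*Proof.* Consider only splitting pairs with $m_v(I)\le8D$. Put $\lambda_v(I)=\dim(L_v(I^0)\cap L_v(I^1))$. The dimension formula for affine hulls reads
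$$r_v(I)=r_v(I^0)+r_v(I^1)-\lambda_v(I)+\mathbf 1[(v,I)\text{ is fresh}].$$
Sum this inside each maximal node that has at most $8D$ flips of $v$, and apply (5) to those maximal nodes. It follows that the number of fresh pairs is at most $R+\sum\lambda_v(I)$.

Define thresholds by $\mu_0=8D$ and
$$\mu_{j+1}=\begin{cases}\mu_j/2&\text{if }\mu_j>D/(4\log D),\\ \mu_j^2/D&\text{otherwise.}\end{cases}$$
The first rule is used $O(\log\log D)$ times, and the second rule squares $\mu_j/D$. So the thresholds fall below 1 after $O(\log\log D)$ steps. It therefore suffices to show that, for each $j$, the pairs with $\mu_{j+1}<m_v(I)\le\mu_j$ have total $\lambda$ at most $2R$. Fix $j$ and divide these pairs into two kinds.

**Unbalanced pairs.** Suppose some half $H$ of $I$ has $m_v(H)\le\mu_{j+1}$. Then $H$ is a maximal node with at most $\mu_{j+1}$ flips of $v$, and $\lambda_v(I)\le r_v(H)$. By (5), these pairs contribute at most $R$.

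**Balanced pairs.** Suppose both halves have more than $\mu_{j+1}$ flips of $v$. Then $\mu_j>2\mu_{j+1}$, so $\mu_j\le D/(4\log D)$ and $\mu_{j+1}=\mu_j^2/D$.

For each $v$, the nodes with more than $\mu_{j+1}$ flips of $v$ form a tree whose leaves are disjoint intervals. Balanced pairs occur at branching nodes of this tree. Hence there are at most $T/\mu_{j+1}$ balanced pairs in total.

Take a balanced pair $(v,I)$ and put $m=m_v(I)$. Let $M=(M^0\ M^1)$ be the $0/1$ matrix whose columns are the views of $v$ in the two halves. Then
$$L_v(I^0)\cap L_v(I^1)=\Bigl\{M^0a:\ M^0a=M^1b,\ \textstyle\sum_i a_i=\sum_i b_i=0\Bigr\}.$$
By Cramer's rule, the solutions $(a,b)$ are spanned by integer vectors with entries of absolute value at most $m!$. Among these, choose $\lambda_v(I)$ solutions whose images $z=M^0a=M^1b$ form a basis of the intersection.

Each such $z$ is an integer combination of at most $m$ differences of views, with coefficients of absolute value at most $m!$. Since $m\cdot m!\le m^m\le2^{D/4}\le n$, property (F1) shows that $z$ is a relation of $v$.

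The solutions can be chosen knowing only the kernel of $M$ and the number of columns of $M^0$. The kernel is specified by at most $m$ rows of $M$, that is, by at most $m^2$ bits. Given $(a,b)$, the vector $z$ can be computed from $x_{I^0}$, because $\sum_ia_i=0$ means that only differences of views are needed. It can likewise be computed from $x_{I^1}$.

Let $y_I$ list the vertices and bases of all balanced pairs at $I$. Lemma 7 applies with
$$\sum_Ib_I=O\Bigl(T\log n+\frac{T}{\mu_{j+1}}\,\mu_j^2\Bigr)=O(T\log n).$$
So the strings $y_I$, with the laminar family of singletons, form a certificate of cost $O(T\log n)$. Its value is the total $\lambda$ of the balanced pairs, which is therefore at most $R$. ∎

### 5.2 Chains and links

A splitting pair $(v,I)$ is *lopsided* if one half of $I$ contains exactly one flip $t$ of $v$ and the other half $H$ contains at least two. We call $t$ the *lone flip* of the pair and write $I_t=I$. A flip is the lone flip of at most one pair. We call $t$ *predictable* if $m_v(I)\le8D$ and $p_t\in\mathcal A_v(H)$.

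**At most $2R$ splitting pairs are not lopsided.** By (5) and (F2), at most $R$ splitting pairs have $m_v(I)=2$. The other non-lopsided pairs have at least two flips in each half, and there are at most $R$ of these too. Indeed, the nodes that split $v$ are the internal vertices of a full binary tree whose leaves are the flips of $v$. In such a tree, the vertices with two leaf children are at least as numerous as those with two internal children.

**At most $T/8+O(R\log\log D)$ lone flips are unpredictable.** The pair of an unpredictable lone flip is fresh or has $m_v(I)>8D$. Lemma 8 bounds the first kind. Each of the $D$ positive heights has at most $T/(8D)$ pairs of the second kind.

For each $v$, partition its lopsided nodes into *chains*: maximal sequences $I_1\subset\dots\subset I_\ell$ with $m_v(I_{i+1})=m_v(I_i)+1$. In the binary tree just described, the lowest node of a chain has a non-lopsided internal child. So there are at most $2R$ chains in total.

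Each lone flip of a chain lies in the left or the right half of its node. The lone flips on one side, taken in the order of the chain, are consecutive flips of $v$.

A *link* is a pair $(t,t')$ of successive lone flips on the same side of a chain, both predictable. We order it so that $I_t\subset I_{t'}$. A chain of length $\ell$ has at least $\ell-2$ successive same-side pairs, and an unpredictable flip belongs to at most two of them. Thus the number $Q$ of links satisfies
$$Q\ge(T-n-2R)-4R-2\bigl(T/8+O(R\log\log D)\bigr)\ge T/2-O(R\log\log D).\tag{6}$$
By (F1) and (F2), each link gives a nonzero relation $p_{t'}-p_t$.

### 5.3 Storing the links on the tree

For a non-leaf node $I$, let $c(I)=\min I^1$. Thus $\sigma_{c(I)}$ is the configuration between the two halves of $I$. For a predictable flip $t$ of $v$, put
$$d_t=p_t-\sigma_{c(I_t)}|_{N(v)}\in\{-1,0,1\}^{N(v)}.$$
Let the string $s_I$ consist of the name of $I$ and two lists:

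1. the triples $(t,v_t,d_t)$ for all predictable $t$ with $I_t=I$;
2. for each vertex $u$ split by $I$, the records of the first and last flips of $u$ in each half of $I$.

**Lemma 9.** $\sum_IK(s_I)=O(T\log n)$.

*Proof.* The second lists use $O(\log n)$ bits per splitting pair. For the first lists we apply Lemma 7.

Given $t$ and $v=v_t$, the vector $d_t$ can be computed from the records of the half that contains $t$. The records of the other half $H$ determine the affine space $\mathcal A_v(H)-\sigma_{c(I)}|_{N(v)}$. This space contains $d_t$ and has dimension less than $8D$. Its points are determined by their values on a computable set of fewer than $8D$ coordinates, so $O(D)$ further bits specify $d_t$.

From either half, the first list therefore costs $O(\log n)$ bits per triple. There are at most $T$ triples in total. ∎

**Lemma 10.** For every link $(t,t')$, the relation $p_{t'}-p_t$ can be computed from $t$, $t'$ and the strings $s_I$ with $I_t\subseteq I\subseteq I_{t'}$.

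*Proof.* Call this set of nodes *the path*. Let $v=v_t$ and fix $u\in N(v)$. The second lists show which nodes of the path split $u$.

**Case 1: no node of the path splits $u$.** We claim that $p_{t'}(u)=p_t(u)$, so the decoder outputs 0 in this coordinate. By symmetry assume $t<t'$. Then $t$ is the only flip of $v$ in $I_t^1$, and it is the last flip of $v$ in $I_{t'}^0$.

Suppose $p_{t'}(u)\ne p_t(u)$. Then $u$ flips between $t$ and $t'$. Since $t'$ is predictable, some flip $t''$ of $v$ in $I_{t'}^0$ has $p_{t''}(u)\ne p_t(u)$. So $u$ also flips between $t''$ and $t$, where $t''<t$.

The smallest node containing all flips of $u$ in $I_{t'}$ therefore contains $t$ and splits $u$. It is not on the path, so it lies inside $I_t^1$.

All flips of $v$ in $I_{t'}^0$ other than $t$ come before $I_t^1$. They therefore all see the same value of $u$, namely $p_{t''}(u)$. They include the flips of $v$ in $I_t^0$. Since $t$ is predictable, it follows that $p_t(u)=p_{t''}(u)$, a contradiction.

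**Case 2: some node of the path splits $u$.** We have
$$p_{t'}(u)-p_t(u)=d_{t'}(u)-d_t(u)+\sigma_{c(I_{t'})}(u)-\sigma_{c(I_t)}(u).$$
It suffices to compute $\sigma_{c(I)}(u)$ for an arbitrary node $I$ of the path. Let $I'$ be a node of the path that splits $u$ and is closest to $I$.

- If $I'=I$, the value can be read from the second list of $s_I$.
- If $I'\subsetneq I$, all flips of $u$ in $I$ lie in $I'$, and hence on one side of $c(I)$. The required value is the state of $u$ before the first of these flips or after the last. Both are recorded in $s_{I'}$.
- If $I'\supsetneq I$, let $H$ be the half of $I'$ that contains $I$. The flips of $u$ in $H$ all lie on one side of $c(I)$. Otherwise the smallest node containing them would contain $I$, split $u$, and be closer to $I$ than $I'$ is. The required value is again the state before the first of these flips or after the last, and both are recorded in $s_{I'}$.

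In the last two cases, the recorded times show which of the two states to use. ∎

### 5.4 The final certificate

For each chain $\tau$ that has a link, choose the side with more links. Let $X_\tau\subseteq[1,D]$ be the set of heights of the nodes $I_t$, over the links $(t,t')$ on that side. Then $\sum_\tau|X_\tau|\ge Q/2$.

Apply Lemma 6 with $N=D+1$, so that $\kappa=O(\log\log D)$. There are at most $2R$ chains, so some laminar family $\mathcal F$ of intervals of heights satisfies
$$\sum_\tau\nu_{\mathcal F}(X_\tau)\ge\frac{Q/2-2R}{4(\kappa+1)}-R.\tag{7}$$

For $J\in\mathcal F$ with $J\subseteq[1,D]$ and a node $I$ of height $\max J$, define the *cluster*
$$P(J,I)=\{I'\subseteq I:\ I'\text{ is a node whose height lies in }J\}.$$
The clusters form a laminar family of sets of nodes. Indeed, if $P(J,I)$ and $P(J',I')$ share a node, then $J$ and $J'$ are nested, say $J\subseteq J'$. Both $I$ and $I'$ contain the shared node, so $I\subseteq I'$, and the clusters are nested.

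We build a certificate from the strings $s_I$ and these clusters. Let $\tau=(I_1,\dots,I_\ell)$ be a chain of $v$, and take $\nu_{\mathcal F}(X_\tau)$ disjoint intervals $J$ as in the definition of $\nu$. For each such $J$, let $I$ be the node of height $\max J$ that contains $I_1$. Since $J\subseteq[\min X_\tau,\max X_\tau]$, we have $I_1\subseteq I\subseteq I_\ell$.

The interval $J$ contains two points of $X_\tau$. Let $(t,t')$ be the link belonging to the lower one. The height of $I_{t'}$ is at most the higher one. So the whole path from $I_t$ to $I_{t'}$ lies in $P(J,I)$. Add the entry
$$\bigl(v,\ P(J,I),\ \{p_{t'}-p_t\}\bigr).$$
Lemma 10 gives (C1).

It remains to check (C2). Entries from the same chain use disjoint sets of heights, so their clusters are disjoint.

For different chains of $v$, note that every node of $P(J,I)$ lies inside $I_\ell$ and has height at least that of $I_1$. Such a node either lies on the tree path from $I_1$ to $I_\ell$, or lies in a subtree hanging off that path. Each hanging subtree contains at most one flip of $v$, and the nodes on the path that split $v$ are exactly the nodes of $\tau$. Thus $P(J,I)$ contains a node of $\tau$ and no node of any other chain of $v$. Clusters used for different chains of $v$ are therefore not nested, and by laminarity they are disjoint.

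By Lemma 9, this certificate has cost $O(T\log n)$. So its value, which is the left side of (7), is at most $R$. It follows that $Q=O(R\log\log D)$. Together with (6), this proves (4), and hence Theorem 1. ∎
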